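\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\z}{\mathbf{z}}
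\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[White-noise Dirichlet data of fixed intensity]{Critical well-posedness of the 2D and 3D Navier--Stokes equations with white-noise Dirichlet data of fixed intensity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Boundary noise, weights, Navier--Stokes equations, critical scaling, Hardy's inequality, rough boundary data}

\begin{abstract}
We construct local solutions of the Navier--Stokes equations on a smooth bounded domain in two or three dimensions when the tangential boundary velocity is a white noise in time. The intensity of the noise is fixed and lies below a threshold that depends only on the domain. The problem is scaling critical, and the solutions take values in spaces weighted by powers of the distance to the boundary outside the Muckenhoupt range. The main step is to solve the Stokes equations with a random drift of Hardy type whose critical norm is infinite.
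\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Noise that enters a parabolic equation through a Dirichlet condition produces solutions which blow up at the boundary. Consider a viscous fluid in a bounded $C^\infty$-domain $\OO\subseteq\R^d$, $d\in\{2,3\}$, whose wall $\Gamma=\partial\OO$ slides with a random velocity:
\begin{equation}\label{eq:NS}
\left\{\begin{aligned}
&\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla\mathfrak p=0,\quad \dv u=0\qquad&&t>0,\ x\in\OO,\\
&u=\textstyle\sum_{i\ge1}g_i(x)\dot W_i(t)&&t>0,\ x\in\Gamma,\\
&u|_{t=0}=u_0&&x\in\OO.
\end{aligned}\right.
\end{equation}
The $W_i$ are independent Brownian motions and the $g_i$ are tangent vector fields on $\Gamma$. The question is whether \eqref{eq:NS} can be solved as a limit of classical problems with smoothed noise.

Da Prato and Zabczyk \cite{DZ} showed that even the one-dimensional heat equation with Dirichlet white noise has no $L^2$-valued solution. Its solution is of size $1/\varrho$, where $\varrho$ is the distance to the boundary. Weighted spaces were later used for linear equations and Lipschitz nonlinearities, see \cite{AB,GP}. For the two-dimensional Navier--Stokes equations, white noise in a Neumann-type condition is treated in \cite{AL}. In three dimensions, \cite{DL} considers Dirichlet noise for the temperature in a coupled model. The closest work is by Agresti, Blessing and Luongo \cite{ABL}. They prove global well-posedness of \eqref{eq:NS} in a two-dimensional channel when the $W_i$ are fractional Brownian motions with Hurst parameter $H>\frac34$. We are not aware of a well-posedness result in the literature for white noise, $H=\frac12$, in either dimension. This value is critical, since the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the intensity of the noise. Short times therefore give no smallness.

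Our starting point is the approach of Denk and Roodenburg \cite{DR} to the heat equation with rough boundary data, which builds on \cite{LV}. Each frequency of the datum is extended into its own boundary layer. The blow-up of the extension is measured by a power of $\varrho$, possibly outside the Muckenhoupt range, and Hardy's inequality exchanges such powers for derivatives. The theorems of \cite{DR} concern linear problems and data of positive smoothness, so we use this method and not their statements.

Throughout, we assume that
\begin{equation}\label{eq:g}
\sum_i\|g_i\|_{C^k(\Gamma)}<\infty\quad\text{for all }k\in\N_0,\qquad\text{and we set}\qquad\sigma:=\sum_i\|g_i\|_{L^\infty(\Gamma)}.
\end{equation}
Let $\eta\in C_{\rm c}^\infty(0,1)$ be non-negative with integral one. For $\eps\in(0,1]$ let $\eta_\eps=\eps^{-1}\eta(\cdot/\eps)$ and
\[
\xi_i^\eps(t):=\int_0^t\eta_\eps(t-s)\dd W_i(s),\qquad\chi_\eps(t):=\int_0^t\eta_\eps(s)\dd s,\qquad c_\eps:=\frac1{2\pi}\int_1^\infty|\hat\eta(\eps s)|^2\frac{\mathrm ds}s .
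\]
Thus $c_\eps=\frac1{2\pi}\log\frac1\eps+O(1)$. Let $u_\eps$ be the maximal strong solution of the Navier--Stokes equations with initial value $u_0$ and boundary condition
\begin{equation}\label{eq:BC}
u_\eps|_\Gamma=\sum_ig_i\xi_i^\eps+c_\eps\chi_\eps S,\qquad S:=\sum_i\big(\nabla_{g_i}g_i+2g_i\dv_\Gamma g_i\big),
\end{equation}
and let $T_\eps$ be its lifespan. Here $\nabla_ab$ is the tangential part of $(a\cdot\nabla)b$.

\begin{theorem}\label{thm:main}
There is a $\sigma_0>0$, depending only on $\OO$, with the following property. Suppose that \eqref{eq:g} holds with $\sigma\le\sigma_0$ and that $u_0\in H^1_0(\OO;\R^d)$ is divergence free. Then there are a stopping time $T_*$, which is almost surely positive, and a random distribution $u$ on $(0,T_*)\times\OO$, both independent of $\eta$, such that the following holds for all $T>0$.
\begin{enumerate}[(i)]
\item As $\eps\to0$, we have $\Prob(T_\eps\le T<T_*)\to0$, and on $\{T<T_*\}$
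\[
u_\eps\to u\quad\text{in probability in }C^{-\alpha}\big([0,T];L^2(\OO,\varrho^\gamma)\big),\qquad\alpha\in(0,1),\ \gamma>1.
\]
\item Let $\n$ be the inner normal. There is a deterministic tangent field $S_0$, quadratic in $(g_i)$, such that on $\{T<T_*\}$
\[
u(t,x+y\n(x))-\tfrac1\pi\log\tfrac1y\,S(x)\to\sum_ig_i(x)\dot W_i(t)+S_0(x)\qquad\text{as }y\downarrow0.
\]
This holds in probability in $L^2(\Gamma)$ after testing with any $\varphi\in C_{\rm c}^\infty(0,T)$.
\item Assume that the strong solution with initial value $u_0$ and zero boundary value exists on $[0,T]$, as is always the case if $d=2$. If $(g_i)$ is replaced by $(\varsigma g_i)$, then $\Prob(T_*\le T)=O(\varsigma^q)$ as $\varsigma\downarrow0$, for every $q<\infty$.
\end{enumerate}
\end{theorem}

The limit is the sum of an explicit extension of the boundary data and the unique maximal solution of an integral equation, see Theorem \ref{thm:remainder}. We point out three features of the result.
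\begin{enumerate}[(i)]
\item \emph{Critical noise of fixed intensity:} the noise is exactly white in time and $\sigma$ does not tend to zero with $\eps$. Neither $u_0$ nor the derivatives of the $g_i$ have to be small. For viscosity $\nu$ the condition becomes $\sigma\le\sigma_0\sqrt\nu$, which is a bound on the Reynolds number of the boundary layer.
\item \emph{Three dimensions and curved walls:} no energy estimate for the nonlinear problem is used, and one proof covers both dimensions.
\item \emph{The counterterm:} up to a constant factor, $S$ is the streaming velocity known for time-periodic flows from Rayleigh \cite{Ra} and Nyborg \cite{Ny}. It vanishes, for example, if $d=2$ and $\sum_i|g_i|^2$ is constant. Divergent boundary terms for subcritical singular equations with interior noise were found in \cite{GH}.
\end{enumerate}

The counterterm only repairs the second Picard iterate. The main obstacle is linear and is present also when $S=0$. The leading part of $u$ is
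\begin{equation}\label{eq:z}
\z(t,x)=\sum_iZ_i(t,\varrho(x))\,\tilde g_i(x),
\end{equation}
where $Z_i$ is a caloric extension of $\dot W_i$ to the half-line and $\tilde g_i$ is an extension of $g_i$ (Sections \ref{sec:line} and \ref{sec:domain}). Hardy's inequality would make $\z$ a perturbation of the Stokes operator if $\varrho|\z|$ were small. However, $yZ_i(t,y)$ is Gaussian with variance of order one, and its values at well-separated scales are almost independent. It is therefore unbounded, however small $\sigma$ is. The following special case of Theorem \ref{thm:linear} overcomes this. The spaces $\HH^s$ are the domains of the powers $A^{s/2}$ of the Stokes operator.

\begin{theorem}\label{thm:introlinear}
Let $\sigma\le\sigma_0$ and $T>0$. Almost surely, for all $w_0\in\HH^1$ and $f\in L^\infty(0,T;\HH^{-1})$, the problem
\[
\partial_tw+Aw+\PP\dv(\z\otimes w+w\otimes\z)=f,\qquad w(0)=w_0,
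\]
has a unique mild solution $w\in C([0,T];\HH^{4/5})$, and $(w_0,f)\mapsto w$ is bounded.
\end{theorem}

We bound the dyadic frequency components of $w$ by a sum over paths through the scales, in the manner of the Feynman--Kac formula for the parabolic Anderson model \cite{CM}. Along each fixed path, the Hardy--Littlewood maximal theorem and Gaussian concentration show that dissipation outweighs the growth caused by $\z$. The principle that a Brownian path is large on few enough scales to permit boundary estimates appears, in a different form, in Krylov's work \cite{Kr}.

Two questions remain open. We do not know whether the bound on $\sigma$ is necessary, nor whether $T_*=\infty$ for $d=2$. Since \cite{ABL} is global in time and allows less spatial smoothness of the noise, it is not contained in Theorem \ref{thm:main}.

\subsection*{Outline}
Section \ref{sec:spaces} collects the function spaces and Hardy inequalities. Section \ref{sec:line} extends white noise and its quadratic interactions to the half-line, and Section \ref{sec:domain} turns these profiles into an approximate solution on $\OO$. The critical linear problem is solved in Section \ref{sec:linear}. Theorem \ref{thm:main} is proved in Section \ref{sec:NS}.

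\subsection*{Notation}
We write $\varrho(x)=\dist(x,\Gamma)$, and $L^2(\OO,\varrho^\gamma)$ is the $L^2$-space for the measure $\varrho^\gamma\dd x$. The norm of $L^2(\OO)$ is $\|\cdot\|$. We use $(a\otimes b)_{kl}=a_kb_l$, $(\dv F)_k=\sum_l\partial_lF_{kl}$ and $\hat h(\tau)=\int e^{-\ii\tau t}h(t)\dd t$. The filtration is the completed filtration of $(W_i)$. The relation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\eps$, and $c>0$ is a constant that may change from line to line. We fix $T>0$ and may assume that $\sigma>0$.

Each term of a series over the noise indices will be the product of a deterministic factor, multilinear in the $g_i$, and a random factor whose moments are bounded uniformly in the indices and in $\eps$. By \eqref{eq:g}, these series converge absolutely in every $L^q(\Omega)$, $q<\infty$, and limits can be taken termwise.

\section{Weighted function spaces}\label{sec:spaces}
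Let $\PP$ be the Helmholtz projection and let $A=-\PP\Delta$ be the Stokes operator with zero boundary values, see \cite{Te}. Its least eigenvalue is $\lambda_1>0$. For $s\in\R$ let $\HH^s$ be the associated Hilbert space with norm $\|w\|_s=\|A^{s/2}w\|$. Then $\HH^1$ consists of the divergence-free fields in $H^1_0$, and $\HH^s\hookrightarrow H^s$ for $s\in[0,2]$. For $j\in\N_0$ let $P_j$ be the spectral projection of $A$ for $[4^j\lambda_1,4^{j+1}\lambda_1)$, so that $\|P_jw\|_s\eqsim2^{sj}\|P_jw\|$.

\begin{lemma}\label{lem:hardy}
We have $\|\varrho^{-s}w\|\lesssim\|w\|_s$ for $s\in[0,\frac32)$, and $\|\varrho^{-s}\nabla w\|\lesssim\|w\|_{1+s}$ for $s\in[0,\frac12)$.
\end{lemma}
\begin{proof}
The second estimate follows from $\|\varrho^{-s}f\|\lesssim\|f\|_{H^s}$ for $s<\frac12$, see \cite[Section 1.4.4]{Gr}. For $s\le1$, the first follows by interpolating between $s=0$ and the classical Hardy inequality. For $s>1$, Hardy's inequality along the normals gives $\|\varrho^{-s}w\|\lesssim\|\varrho^{1-s}\nabla w\|$, and the second estimate applies.
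\end{proof}

For a Banach space $X$ and $\alpha\in(0,1)$, let $C_TX=C([0,T];X)$ and $C^\alpha_TX=C^\alpha([0,T];X)$. The space $C_T^{\alpha-1}X=C^{\alpha-1}([0,T];X)$ consists of the derivatives $\dot F$ of functions $F\in C^\alpha_TX$ with $F(0)=0$, with the norm of $F$. It contains $L^\infty(0,T;X)$. By Young's theorem \cite{Yo}, a bounded product $X_1\times X_2\to X_3$ induces a bounded product
\begin{equation}\label{eq:young}
C_T^{-\alpha}X_1\times C_T^\beta X_2\to C_T^{-\alpha}X_3,\qquad0<\alpha<\beta<1.
\end{equation}
Let $\cI f(t):=\int_0^te^{-(t-s)A}f(s)\dd s$.

\begin{lemma}\label{lem:schauder}
Let $0<\beta\le\alpha<1$ and $r+2\beta<s+2\alpha$. Then $\cI\colon C_T^{\alpha-1}\HH^s\to C_T^\beta\HH^r$ is bounded.
\end{lemma}
\begin{proof}
Let $F\in C_T^\alpha\HH^s$ have norm one and vanish at $0$, and extend it by zero to $t<0$. After integration by parts,
\[
P_j\cI\dot F(t)=\int_0^\infty Ae^{-aA}P_j\big(F(t)-F(t-a)\big)\dd a .
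\]
As an $L^2$-valued function, this has supremum norm $\lesssim2^{-(s+2\alpha)j}$ and $C^\alpha$-seminorm $\lesssim2^{-sj}$. Hence its $C^\beta$-norm is $\lesssim2^{-(s+2\alpha-2\beta)j}$. Multiply by $2^{rj}$ and sum.
\end{proof}

From now on, let $\kappa:=\frac1{200}$ and
\[
\XX^s_T:=C_T^\kappa\HH^s,\qquad\FF_T:=C_T^{-\kappa/2}\HH^{-1}+C_T^{-1/2-2\kappa}\HH^0 .
\]
By Lemma \ref{lem:schauder},
\begin{equation}\label{eq:IF}
\cI\colon\FF_T\to C_T^{2\kappa}\HH^{19/20}\quad\text{is bounded.}
\end{equation}
Blow-up at the boundary will be measured in the following spaces.
\begin{enumerate}[(i)]
\item \emph{Functions of order $a$:} $\WW_T^a$ is the space of functions on $[0,T]\times\OO$ with finite norm $\sup_x\varrho(x)^a\|f(\cdot,x)\|_{C^\kappa_T}$. Orders add under multiplication. Since $\varrho^{-1/4}\in L^2(\OO)$, Lemma \ref{lem:hardy} shows that
\begin{equation}\label{eq:order}
\PP\colon\WW_T^{5/4}\to C_T^\kappa\HH^{-1}\quad\text{is bounded.}
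\end{equation}
\item \emph{Drifts:} $\DD_T$ is the space of vector fields $b$ with $(\varrho^{1+\kappa}b,\varrho^{2+\kappa}\nabla b)\in C_TC_{\rm b}(\OO)$, with norm $\sup_{t,x}\varrho^{1+\kappa}(|b|+\varrho|\nabla b|)$.
\item \emph{Profiles:} $\cP_T$ is the Fr\'echet space of functions $V$ on $[0,T]\times(0,1]$ with $V(0,\cdot)=0$ and finite seminorms
\[
\sup_{0<y\le1}y^{\lambda+n}\|\partial_y^nV(\cdot,y)\|_{C_T^\alpha},\qquad n\in\N_0,\quad0<2\alpha<\lambda<1 .
\]
We write $V'=\partial_yV$ and $JV(t,y)=\int_0^yV(t,y')\dd y'$.
\end{enumerate}

\section{Extension of white noise to the half-line}\label{sec:line}
This section constructs the boundary layer profiles. Let $\cL=\partial_t+1-\partial_y^2$ and $\mu=\mu(\tau)=\sqrt{1+\ii\tau}$. The bounded solution of $\cL Z=0$ on $\R\times\R_+$ with smooth bounded boundary value $h$ is
\begin{equation}\label{eq:ext}
\ext h(t,y)=\int_0^\infty\frac{y\,e^{-s-y^2/(4s)}}{\sqrt{4\pi s^3}}\,h(t-s)\dd s .
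\end{equation}
This is the Fourier multiplier in time with symbol $e^{-\mu y}$. For $h_1,h_2\in C_{\rm c}^\infty(\R)$ and $k\in\{1,2\}$, let $Q^k[h_1,h_2]$ be the bounded function that vanishes at $y=0$ and solves
\[
\cL Q^1=(\ext h_1)(\ext h_2),\qquad\cL Q^2=(J\ext h_1)(\ext h_2)' .
\]
These operations are causal: their values up to time $t$ depend only on the inputs up to time $t$. We may therefore stop the $W_i$ at time $T$, so that $\xi_i^\eps\in C_{\rm c}^\infty(0,\infty)$. With $\beta_1=1$ and $\beta_2=-2$, define
\begin{gather*}
Z_i^\eps=\ext\xi_i^\eps,\qquad\theta_i^\eps(t,y)=-\int_y^\infty Z_i^\eps(t,y')\dd y',\qquad\zeta_i^\eps=\theta_i^\eps(\cdot,0),\\
V_{ij}^{\eps,k}=Q^k[\xi_i^\eps,\xi_j^\eps]-\delta_{ij}\beta_kc_\eps\ext\chi_\eps .
\end{gather*}
Dropping the superscript $\eps$, we have $\theta_i'=Z_i$, $\cL\theta_i=0$ and
\begin{equation}\label{eq:V}
\cL V^1_{ij}=Z_iZ_j,\qquad\cL V^2_{ij}=(\theta_i-\zeta_i)Z_j',\qquad V^k_{ij}(\cdot,0)=-\delta_{ij}\beta_kc_\eps\chi_\eps .
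\end{equation}

\begin{proposition}\label{prop:profiles}
Let $q<\infty$ and $\alpha\in(0,1)$.
\begin{enumerate}[(i)]
\item The profiles $\theta_i^\eps$ and $V^{\eps,k}_{ij}$ are bounded in $L^q(\Omega;\cP_T)$ and converge there as $\eps\to0$. The same holds for $\zeta_i^\eps$ in $L^q(\Omega;C_T^{-\alpha})$. The limits, labelled by $\eps=0$, are adapted and independent of $\eta$.
\item There are constants $b_1,b_2$ such that, as $y\downarrow0$,
\[
Z_i^0(\cdot,y)\to\dot W_i,\qquad\theta_i^0(\cdot,y)\to\zeta_i^0,\qquad V^{0,k}_{ij}(\cdot,y)-\delta_{ij}\tfrac{\beta_k}\pi\log y\to\delta_{ij}b_k
\]
in $L^2(\Omega)$, after testing with any $\varphi\in C_{\rm c}^\infty(0,T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: reduction to second moments.} All profiles vanish at $t=0$. We give formulas for their time increments, and define the limits by putting $\hat\eta_0=1$ in these formulas. The formulas are holomorphic in $y\in\Sigma:=\{0<|y|<2,\ |\arg y|<\pi/8\}$. Let $0<2\alpha<\lambda<1$ and choose $\delta>0$ with $2\alpha+4\delta<\lambda$. For each profile $V^\eps$ we will show that $D=V^0$ and $D=\eps^{-\delta}(V^\eps-V^0)$ satisfy
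\begin{equation}\label{eq:second}
\|D(t,y)-D(t',y)\|_{L^2(\Omega)}\lesssim|t-t'|^\alpha|y|^{-\lambda},\qquad t,t'\in[0,T],\ y\in\Sigma .
\end{equation}
Cauchy's estimate then gives the same bound for $y^n\partial_y^nD$ on $(0,1]$. These variables lie in the Wiener chaoses of order at most two, on which all $L^q(\Omega)$-norms are equivalent \cite{Nu}. By Kolmogorov's criterion, $\partial_y^nD(\cdot,y)$ has norm $\lesssim y^{-\lambda-n}$ in $L^q(\Omega;C_T^{\alpha'})$ for $\alpha'<\alpha$. Finally, for $\lambda'>\lambda$ and with norms in $C_T^{\alpha'}$,
\[
\sup_{y\le1}y^{\lambda'+n}\|\partial_y^nD(\cdot,y)\|\le\|\partial_y^nD(\cdot,1)\|+\int_0^1y^{\lambda'+n}\|\partial_y^{n+1}D(\cdot,y)\|\dd y .
\]
So \eqref{eq:second} implies the assertion for the profiles.

\textit{Step 2: the symbols.} Let $\tau=\tau_1+\tau_2$, $\mu=\mu(\tau)$, $\mu_k=\mu(\tau_k)$ and
\[
R(\nu):=\frac{e^{-\mu y}-e^{-\nu y}}{\nu^2-\mu^2}=\frac y{\mu+\nu}\int_0^1e^{-((1-a)\mu+a\nu)y}\dd a .
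\]
This function vanishes at $y=0$ and solves $(\mu^2-\partial_y^2)R=e^{-\nu y}$. Hence
\[
Q^k[h_1,h_2](t,y)=\frac1{4\pi^2}\iint e^{\ii\tau t}v^k\,\hat h_1(\tau_1)\hat h_2(\tau_2)\dd\tau_1\dd\tau_2,
\]
where
\begin{equation}\label{eq:vk}
v^1=R(\mu_1+\mu_2),\qquad v^2=\frac{\mu_2}{\mu_1}\big(R(\mu_1+\mu_2)-R(\mu_2)\big)=\mu_2\int_0^1\partial_\nu R(\mu_2+a\mu_1)\dd a .
\end{equation}
For $|\arg\nu|\le\pi/3$ and $y\in\Sigma$, the integral formula for $R$ gives
\[
|R(\nu)|\lesssim\max\{|\mu|,|\nu|\}^{-2}e^{-c\min\{|\mu|,|\nu|\}|y|}.
\]
By Cauchy's estimate, $\nu\partial_\nu R$ obeys the same bound for $|\arg\nu|\le\pi/4$. Moreover, $|\mu_2+a\mu_1|\ge|\mu_2|$ for $a\ge0$. With $M=\max\{|\mu|,|\mu_2|\}$ and $\ell=\min\{|\mu|,|\mu_2|\}$ we obtain
\begin{equation}\label{eq:vbound}
|v^k|\lesssim M^{-2}e^{-c\ell|y|}.
\end{equation}
Note that $|\mu|^2\eqsim1+|\tau|$ and $|\tau_1|+|\tau_2|\lesssim M^2$. Direct integration gives, for $a\in(0,2)$,
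\begin{equation}\label{eq:integrals}
\begin{gathered}
\int|\mu|^{a-2}e^{-c|\mu||y|}\dd\tau+\iint M^{a-4}e^{-c\ell|y|}\dd\tau\dd\tau_2\lesssim|y|^{-a},\\
\iint\ell^{-2}M^{a-2}e^{-cM|y|}\dd\tau\dd\tau_2\lesssim|y|^{-a}\log\frac4{|y|}.
\end{gathered}
\end{equation}

\textit{Step 3: the centred parts.} The variable $\theta_i^\eps(t,y)$ is a Wiener integral over $[0,T]$, and $V^{\eps,k}_{ij}(t,y)-\E V^{\eps,k}_{ij}(t,y)$ is a double Wiener integral over $[0,T]^2$. Up to constants, their kernels are the Fourier transforms of
\[
e^{\ii\tau t}\mu^{-1}e^{-\mu y}\hat\eta_\eps(\tau)\qquad\text{and}\qquad e^{\ii\tau t}v^k\hat\eta_\eps(\tau_1)\hat\eta_\eps(\tau_2).
\]
We use the It\^o isometry, Plancherel's theorem and
\[
|e^{\ii\tau t}-e^{\ii\tau t'}|\lesssim|t-t'|^\alpha|\mu|^{2\alpha},\qquad|\hat\eta_\eps|\le1,\qquad|\hat\eta_\eps(\tau)-1|\lesssim(\eps|\tau|)^\delta .
\]
Then \eqref{eq:second} for these parts follows from \eqref{eq:vbound} and \eqref{eq:integrals} with $a=4\alpha+4\delta$. For $\zeta_i^\eps$ we use
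\begin{equation}\label{eq:primitive}
|\tau|^{-1}|e^{\ii\tau t}-e^{\ii\tau t'}|\lesssim|t-t'|^\beta|\mu|^{2\beta-2},\qquad\beta\in(0,1).
\end{equation}
If $\beta+\delta<1$, then $\int|\mu|^{4\beta+4\delta-6}\dd\tau<\infty$. Hence the integrals of $\zeta^0_i$ and $\eps^{-\delta}(\zeta_i^\eps-\zeta_i^0)$ over $[t',t]$ have $L^2(\Omega)$-norm $\lesssim|t-t'|^\beta$. Kolmogorov's criterion gives the assertion for $\zeta_i^\eps$.

\textit{Step 4: the means.} These vanish unless $i=j$. Let $\omega_k(\tau_2)=0$ for $|\tau_2|\le1$ and
\[
\omega_1(\tau_2)=\frac1{2|\tau_2|},\qquad\omega_2(\tau_2)=\frac\ii{2\tau_2}-\frac1{|\tau_2|}\qquad\text{for }|\tau_2|>1 .
\]
Since $|\hat\eta_\eps|^2$ is even, $\beta_kc_\eps=\frac1{2\pi}\int\omega_k|\hat\eta_\eps|^2$. We claim that $r^k:=v^k-\omega_ke^{-\mu y}$ satisfies
\begin{equation}\label{eq:rbound}
|\mu|^{-2}|r^k|\lesssim M^{-4}e^{-c\ell|y|}+\ell^{-2}M^{-2}e^{-cM|y|}.
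\end{equation}
If $|\tau_2|<4(1+|\tau|)$, then $|\mu|\eqsim M$ and $|\mu_2|\eqsim\ell$, so the claim follows from \eqref{eq:vbound} and $|\omega_k|\lesssim|\mu_2|^{-2}$. Otherwise $M=|\mu_2|$ and $\ell=|\mu|$. With $\nu=\sqrt{\ii\tau_2}$, and up to factors $1+O(\ell^2/M^2)$, we then have
\begin{equation}\label{eq:expand}
\begin{gathered}
\mu_1\approx\bar\nu,\qquad\mu_2\approx\nu,\qquad\mu_2/\mu_1\approx\ii\sgn\tau_2,\\
(\mu_1+\mu_2)^2-\mu^2=1+2\mu_1\mu_2\approx2|\tau_2|,\qquad\mu_2^2-\mu^2=-\ii\tau_1\approx\ii\tau_2 .
\end{gathered}
\end{equation}
Thus the coefficient of $e^{-\mu y}$ in \eqref{eq:vk} is $\omega_k+O(\ell^2M^{-4})$, and the other terms are $O(M^{-2}e^{-cM|y|})$. This proves \eqref{eq:rbound}.

By translation invariance and causality, $\E V_{ii}^{\eps,k}(t,y)$ is the integral over $[0,t]$ of the function $Q^k[\eta_\eps,\eta_\eps]-\beta_kc_\eps\ext\eta_\eps$, which vanishes for negative times. The Fourier transform of this function is
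\[
U^\eps(\tau,y)=\frac1{2\pi}\int r^k\hat\eta_\eps(\tau-\tau_2)\hat\eta_\eps(\tau_2)\dd\tau_2+e^{-\mu y}e_\eps(\tau),
\]
where $e_0:=0$ and
\[
e_\eps(\tau)=\frac1{2\pi}\int\omega_k(\tau_2)\hat\eta_\eps(\tau_2)\big(\hat\eta_\eps(\tau-\tau_2)-\hat\eta_\eps(\tau)\hat\eta_\eps(-\tau_2)\big)\dd\tau_2 .
\]
We have $|e_\eps(\tau)|\lesssim\min\{1,\eps|\tau|\}\log(2/\eps)\lesssim\eps^\delta|\mu|^{4\delta}$. The increments of the mean are
\[
\frac1{2\pi}\int\frac{e^{\ii\tau t}-e^{\ii\tau t'}}{\ii\tau}\,U^\eps(\tau,y)\dd\tau .
\]
Now \eqref{eq:primitive} with $\beta=\alpha$, \eqref{eq:rbound} and \eqref{eq:integrals} with $a=2\alpha+4\delta$ give \eqref{eq:second} for the means. This completes the proof of (i).

\textit{Step 5: the boundary values.} Testing with $\varphi$ replaces $e^{\ii\tau t}$ in Step 3 by the rapidly decreasing factor $\hat\varphi(-\tau)$. As $y\downarrow0$, we have $e^{-\mu y}\to1$ and $v^k\to0$. Dominated convergence gives the first two limits in (ii) and shows that the centred part of $V^{0,k}_{ij}$ tends to zero.

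For the mean, choose $\psi\in C_{\rm c}^\infty(\R)$ with $\psi(t)=\int_t^\infty\varphi$ for $t\ge0$. The tested mean equals $\frac1{2\pi}\int U^\eps(\tau,y)\hat\psi(-\tau)\dd\tau$ for $\eps>0$, and hence also for $\eps=0$. Let $r_\infty^k=0$ for $|\tau_2|\le1$, and otherwise let
\[
r^1_\infty=-\frac{e^{-(\nu+\bar\nu)y}}{2|\tau_2|},\qquad r_\infty^2=\frac{e^{-\nu y}}{|\tau_2|}-\frac{\ii e^{-(\nu+\bar\nu)y}}{2\tau_2}.
\]
By \eqref{eq:vbound} and \eqref{eq:expand}, $|r^k-r^k_\infty|\lesssim|\mu|^2|\mu_2|^{-4}$ uniformly in $y>0$. This difference tends to zero as $y\downarrow0$. So the tested mean is $\psi(0)\frac1{2\pi}\int r_\infty^k\dd\tau_2+o(1)$. Recall that $\int_1^\infty e^{-a\sqrt s}\frac{\mathrm ds}s=-2(\log a+\gamma_{\rm E})+o(1)$ as $a\to0$ with $\operatorname{Re}a>0$, where $\gamma_{\rm E}$ is Euler's constant. This gives the last limit, with $b_1=(\gamma_{\rm E}+\frac12\log2)/\pi$ and $b_2=-2\gamma_{\rm E}/\pi$.
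\end{proof}

\section{Localisation of the extension to domains}\label{sec:domain}
We now build a divergence-free extension of the boundary data \eqref{eq:BC} that solves the equation up to an error in $\FF_T$.

Choose $r_0\in(0,1]$ such that $\varrho$ and the nearest-point projection $x\mapsto\bar x\in\Gamma$ are smooth on $\{\varrho\le r_0\}$, and such that $r_0\sum_i\|g_i\|_{C^1}\le\sigma$. Let $\n=\nabla\varrho$ on this collar. Fix $\vartheta\in C_{\rm c}^\infty(-1,1)$ equal to one near $0$. For a smooth tangent field $a$ on $\Gamma$, set
\[
\tilde a(x)=\vartheta(\varrho/r_0)\big(1-\tfrac12\varrho\Delta\varrho\big)a(\bar x),\qquad a^\sharp=\dv(\tilde a\otimes\n-\n\otimes\tilde a).
\]
Then $\tilde a\cdot\n=0$. The middle factor ensures that
\begin{equation}\label{eq:transport}
2\partial_\n\tilde a+\tilde a\Delta\varrho=0\quad\text{on }\Gamma .
\end{equation}
By the choice of $r_0$, with a constant depending only on $\OO$,
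\begin{equation}\label{eq:sigma}
\sum_i\sigma_i\le C\sigma,\qquad\text{where }\sigma_i:=\sup_\OO\big(|\tilde g_i|+\varrho|\nabla\tilde g_i|\big).
\end{equation}
Below, profiles are evaluated at $y=\varrho(x)$. As in Kato's boundary layer corrector \cite{Ka}, we use the divergence of an antisymmetric matrix: for every profile $V$, the field
\begin{equation}\label{eq:divfree}
V'\tilde a+Va^\sharp=\dv\big(V(\tilde a\otimes\n-\n\otimes\tilde a)\big)
\end{equation}
is divergence free. The choice $V=y$ shows that $a^\sharp\cdot\n=-\dv\tilde a$, which equals $-\dv_\Gamma a$ on $\Gamma$.

Since $\int_\Gamma\dv_\Gamma g_i=0$, there is a harmonic function $\phi_i$ with $\partial_\n\phi_i=g_i^\sharp\cdot\n$ on $\Gamma$. The field $k_i:=(g_i^\sharp-\nabla\phi_i)|_\Gamma$ is then tangent. Let $\mathcal A^\eps$ be the family of the pairs
\[
(-k_i,\theta_i^\eps),\qquad(-\nabla_{g_i}g_j,V^{\eps,1}_{ij}),\qquad(g_j\dv_\Gamma g_i,V^{\eps,2}_{ij}),\qquad i,j\ge1.
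\]
For $\eps\in[0,1]$ define $z_\eps:=\z_\eps+z_\eps^\flat-p_\eps$, where
\begin{equation}\label{eq:zdef}
\z_\eps=\sum_iZ_i^\eps\tilde g_i,\qquad z_\eps^\flat=\sum_i\theta_i^\eps g_i^\sharp+\sum_{(a,V)\in\mathcal A^\eps}\big(V\tilde a+(JV)a^\sharp\big),\qquad p_\eps=\sum_i\zeta_i^\eps\nabla\phi_i .
\end{equation}
The field $\z$ in \eqref{eq:z} is $\z_0$.

\begin{proposition}\label{prop:extension}
For $\eps>0$, the field $z_\eps$ is smooth on $[0,T]\times\overline\OO$, is divergence free, vanishes at $t=0$ and has the boundary value \eqref{eq:BC}. Let
\[
f_\eps:=\PP\big(\partial_tz_\eps-\Delta z_\eps+(z_\eps\cdot\nabla)z_\eps\big).
\]
Then $(\z_\eps,z_\eps^\flat,p_\eps,f_\eps)$ is bounded, and converges as $\eps\to0$, in
\[
L^q\Big(\Omega;\big(\DD_T\cap C_TL^2(\OO,\varrho^\gamma)\big)\times\WW_T^{1/8}\times C_T^{-\alpha}C^1(\overline\OO)\times\FF_T\Big)
\]
for all $q<\infty$, $\gamma>1$ and $\alpha\in(0,1)$. The limit $(\z_0,z_0^\flat,p_0,f_0)$ is adapted and independent of $\eta$.
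\end{proposition}

\begin{proof}
\textit{Step 1: the field $z_\eps$.} We omit $\eps$. By \eqref{eq:divfree}, $\dv z=0$. On $\Gamma$, the term $\theta_ig_i^\sharp-\zeta_i\nabla\phi_i=\zeta_ik_i$ cancels against the pair $(-k_i,\theta_i)$. By \eqref{eq:V}, the other pairs contribute $c_\eps\chi_\eps S$. This gives \eqref{eq:BC}.

If $V\in\cP_T$, then $\partial_y^nV$ has order $n+\frac18$ and $JV$ has order $-\frac78$. In particular, $Z_i$ has order $\frac98$ and $Z_i'$ has order $\frac{17}8$. Furthermore, the seminorms of $\theta_i$ bound $y^{1+\lambda}Z_i$ and $y^{2+\lambda}Z_i'$ in $C_T^{\lambda/4}$ for every $\lambda\in(0,1)$. The assertions about $\z_\eps$, $z_\eps^\flat$ and $p_\eps$ therefore follow from Proposition \ref{prop:profiles}.

For $f_\eps$, we write $\equiv$ for equality up to terms of the following types:
\begin{enumerate}[(a)]
\item gradients;
\item $F$ or $\zeta_iF$, where $F$ is a continuous multilinear function of the profiles in $\cP_T$ with values in $\WW_T^{5/4}$;
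\item $(\partial_tJV)(\cdot,1)\,a^\sharp$ with $(a,V)\in\mathcal A$.
\end{enumerate}
After applying $\PP$, all such terms converge in $\FF_T$. For (b) this follows from \eqref{eq:order} and \eqref{eq:young}. For (c) it follows because $V\mapsto JV(\cdot,1)$ is continuous from $\cP_T$ to $C_T^{1/2-2\kappa}$. It thus suffices to show that $\partial_tz-\Delta z+(z\cdot\nabla)z\equiv0$.

\textit{Step 2: the linear part.} For a profile $Y$ and a smooth field $b$ supported in the collar,
\[
(\partial_t-\Delta)(Yb)=(\cL Y)b-Y'(2\partial_\n b+b\Delta\varrho)-Y(b+\Delta b).
\]
For every summand of $\z+z^\flat$, the last two terms have order $\frac98$. For $Z_i\tilde g_i$ this uses \eqref{eq:transport}. Moreover,
\[
\cL JV=(\partial_t+1)JV(\cdot,1)-V'(\cdot,1)+\int_1^y\cL V\dd y' .
\]
The products $Z_iZ_j$ and $\theta_iZ_j'$ have order $\frac94$, and integration from $1$ to $y$ lowers this to $\frac54$. Likewise, $\int_1^yZ_j'$ has order $\frac98$. Hence $(\cL JV)a^\sharp\equiv0$ by \eqref{eq:V}. Since $(\partial_t-\Delta)p$ is a gradient,
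\begin{equation}\label{eq:linpart}
(\partial_t-\Delta)z\equiv\sum_{i,j}\Big((\theta_i-\zeta_i)Z_j'\,(g_j\dv_\Gamma g_i)^{\sim}-Z_iZ_j\,(\nabla_{g_i}g_j)^{\sim}\Big).
\end{equation}

\textit{Step 3: the nonlinear part.} The term $(p\cdot\nabla)p$ is a gradient and $((\z+z^\flat)\cdot\nabla)p$ is of type (b). So $(z\cdot\nabla)z\equiv(z\cdot\nabla)(\z+z^\flat)$. We use
\[
(z\cdot\nabla)(Yb)=(z\cdot\n)Y'b+Y(z\cdot\nabla)b
\]
and, in the collar,
\begin{equation}\label{eq:normal}
z\cdot\n=-\sum_i(\theta_i-\zeta_i)\dv\tilde g_i+\sum_i\zeta_i(g_i^\sharp-\nabla\phi_i)\cdot\n+\sum_{(a,V)\in\mathcal A}(JV)\,a^\sharp\cdot\n .
\end{equation}
Each product below contains at most one factor $\zeta_i$, which we ignore when counting orders. Then $z$ has order $\frac98$ and $z\cdot\n$ has order $\frac18$. It follows that $(z\cdot\nabla)z^\flat\equiv0$ and $Z_j((z-\z)\cdot\nabla)\tilde g_j\equiv0$. By the choice of $\phi_i$, the second sum in \eqref{eq:normal} has order $-1$. The third has order $-\frac78$. Their products with $Z_j'$ have order $\frac54$. We are left with
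\begin{equation}\label{eq:nonlinpart}
(z\cdot\nabla)z\equiv\sum_{i,j}\Big(Z_iZ_j\,(\tilde g_i\cdot\nabla)\tilde g_j-(\theta_i-\zeta_i)Z_j'\,\tilde g_j\dv\tilde g_i\Big).
\end{equation}

\textit{Step 4: cancellation.} Add \eqref{eq:linpart} and \eqref{eq:nonlinpart}. The coefficient of $(\theta_i-\zeta_i)Z_j'$ vanishes on $\Gamma$, so this term has order $\frac54$. The coefficient of $Z_iZ_j$ is $\psi_{ij}\n+O(\varrho)$, where $\psi_{ij}=\n\cdot(\tilde g_i\cdot\nabla)\tilde g_j$. Finally, $Y=\int_1^yZ_iZ_j\dd y'$ has order $\frac54$, and
\[
Z_iZ_j\psi_{ij}\n=\nabla(Y\psi_{ij})-Y\nabla\psi_{ij}\equiv0 .\qedhere
\]
\end{proof}

\section{The Stokes equations with a critical random drift}\label{sec:linear}
For $b\in\DD_T$, define $\cC_bw=\PP\dv(b\otimes w+w\otimes b)$ by
\begin{equation}\label{eq:C}
\langle\cC_bw,\phi\rangle=-\int_\OO(b\otimes w+w\otimes b):\nabla\phi\dd x,\qquad w\in\HH^{3/4},\ \phi\in\HH^{11/8}.
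\end{equation}
The integral converges by Lemma \ref{lem:hardy}, since $|b|\lesssim\varrho^{-9/8}$. In this section we invert $\id+\cI\cC_{\z_\eps}$, uniformly in $\eps$ and with a small loss of regularity.

\begin{theorem}\label{thm:linear}
For every $q>1/\kappa$ there is a $\sigma(q)>0$, depending only on $q$ and $\OO$, such that the following holds if $\sigma\le\sigma(q)$. There are random variables $K_\eps$, $\eps\in[0,1]$, which are bounded in $L^q(\Omega)$ and have the following property almost surely. For all $t\in(0,T]$, $s\in[\frac{17}{20},\frac{19}{20}]$ and $h\in\XX_t^s$, the equation
\begin{equation}\label{eq:lin}
w+\cI\cC_{\z_\eps}w=h
\end{equation}
has a unique solution $w=:\cR_\eps h$ in $C_t\HH^{4/5}$, and
\[
\|\cR_\eps h\|_{\XX_t^{s-1/20}}\le K_\eps\|h\|_{\XX_t^s}.
\]
Moreover, as operators from $\XX_T^{19/20}$ to $\XX_T^{4/5}$,
\begin{equation}\label{eq:Rdiff}
\|\cR_\eps-\cR_0\|\lesssim K_\eps K_0\|\z_\eps-\z_0\|_{\DD_T},\qquad\|\cR_0-\id\|\lesssim K_0\|\z_0\|_{\DD_T}.
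\end{equation}
\end{theorem}

\begin{remark}
We set $\sigma_0:=\sigma(2/\kappa)$. Theorem \ref{thm:introlinear} is the case $\eps=0$ and $h=e^{-\cdot A}w_0+\cI f$. The estimates are pathwise, so $h$ need not be adapted.
\end{remark}

The proof rests on two lemmas. Both concern the size of the drift as seen at frequency $2^j$,
\[
M_j[b](t):=\sup_{x\in\OO}\,\min\{1,2^j\varrho\}^{9/8}\big(|b|+\varrho|\nabla b|\big)(t,x).
\]
Let $a_n=c\,2^{-|n|/40}$, with $c$ chosen such that $\sum_{n\in\mathbb Z}a_n=1$.

\begin{lemma}\label{lem:shell}
Let $b\in\DD_T$ and $s\in[\frac{31}{40},\frac{39}{40}]$. With $C$ depending only on $\OO$,
\begin{equation}\label{eq:shell}
2^{sj}\|P_j\cC_bw\|\le C\,2^jM_j[b]\sum_{l\ge0}a_{j-l}\,2^{sl}\|P_lw\|,\qquad w\in\HH^s .
\end{equation}
Consequently,
\begin{equation}\label{eq:Cmap}
\|\cC_bw\|_{C_T\HH^{s-2-\kappa}}+\|\cI\cC_bw\|_{\XX_T^{s-4\kappa}}\lesssim\|b\|_{\DD_T}\|w\|_{C_T\HH^s}.
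\end{equation}
\end{lemma}
\begin{proof}
Write $M_j=M_j[b]$, so that $|b|+\varrho|\nabla b|\le M_j(1+(2^j\varrho)^{-9/8})$. Let $w$ and $\phi$ be unit vectors in the ranges of $P_l$ and $P_j$. They are smooth and vanish on $\Gamma$.

If $l\le j$, we integrate by parts in \eqref{eq:C}. There is no boundary term, since $|b||w||\phi|=O(\varrho^{1-\kappa})$. By Lemma \ref{lem:hardy},
\[
|\langle\cC_bw,\phi\rangle|\lesssim M_j\big(\|\nabla w\|+\|\varrho^{-1}w\|\big)\big(\|\phi\|+2^{-9j/8}\|\varrho^{-9/8}\phi\|\big)\lesssim M_j2^l .
\]
If $l>j$, we use \eqref{eq:C} as it stands and obtain
\[
|\langle\cC_bw,\phi\rangle|\lesssim M_j\big(\|w\|\|\nabla\phi\|+2^{-9j/8}\|\varrho^{-3/4}w\|\|\varrho^{-3/8}\nabla\phi\|\big)\lesssim M_j2^{(3l+j)/4}.
\]
Multiplied by $2^{s(j-l)}$, these bounds become $2^jM_j2^{-(1-s)(j-l)}$ and $2^jM_j2^{-(s-3/4)(l-j)}$. This proves \eqref{eq:shell}.

Since $M_j\le2^{(1+\kappa)j}\|b\|_{\DD_T}$, the first estimate in \eqref{eq:Cmap} follows from the convolution inequality in $\ell^2$. The second follows from Lemma \ref{lem:schauder} with $\alpha=1-\kappa/4$ and $\beta=\kappa$.
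\end{proof}

\begin{lemma}\label{lem:gauss}
Let $\eps\in[0,1]$ and $M_j=M_j[\z_\eps]$. Then $\|M_j(t)\|_{L^q(\Omega)}\le C_q\sigma2^j$ for all $q<\infty$. Furthermore, there is a $C_0$, depending only on $\OO$, such that for every interval $I\subseteq[0,T]$, every deterministic step function $m\colon I\to\N_0$ and $0\le\beta\le(C_0\sigma^2)^{-1}$,
\begin{equation}\label{eq:gauss}
\E\exp\Big(\beta\int_IM_{m(t)}(t)^2\dd t\Big)\le2\exp\Big(C_0\beta\sigma^2\int_I4^{m(t)}\dd t\Big).
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1: moments.} The variables $\partial_y^kZ_i^\eps(t,y)$ are centred Gaussian, with variance at most a multiple of $\int|\mu|^{2k}e^{-c|\mu|y}\dd\tau\lesssim y^{-2-2k}$. The fundamental theorem of calculus shows that
\[
X_{i,n}:=\sup_{2^{-n-1}\le y\le2^{-n}}\big(|Z_i^\eps|+y|\partial_yZ_i^\eps|\big)(t,y)
\]
has $L^q(\Omega)$-norm at most $C_q2^n$. Moreover,
\[
M_j(t)\le\sum_i\sigma_i\sum_{n\ge0}\min\{1,2^{j-n}\}^{9/8}X_{i,n}.
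\]
Together with \eqref{eq:sigma}, this gives the moment bound.

\textit{Step 2: concentration.} The quantity $F=(\int_IM_{m(t)}(t)^2\dd t)^{1/2}$ is a continuous seminorm of the Gaussian field $\z_\eps\in\DD_T$. By Step 1,
\[
(\E F)^2\le C\sigma^2\int_I4^{m(t)}\dd t .
\]
Let $L$ be the supremum of this seminorm over the unit ball of the Cameron--Martin space. This ball consists of the fields $\sum_i\ext(\eta_\eps*h_i)\tilde g_i$ with $\sum_i\|h_i\|^2_{L^2(0,T)}\le1$, where $\eta_0*h_i:=h_i$.

The kernel in \eqref{eq:ext} and its image under $y\partial_y$ are bounded by $Cy^{-2}(1+s/y^2)^{-3/2}$. Hence, with $\mathcal M$ the Hardy--Littlewood maximal operator,
\[
\sup_{y>0}\big(|\ext h|+y|\partial_y\ext h|\big)(t,y)\le C\mathcal Mh(t).
\]
The maximal theorem and \eqref{eq:sigma} give $L\le C\sigma$. This bound is independent of $I$ and $m$.

The Gaussian concentration inequality \cite[Chapter 4]{Bo} states that $\Prob(F>\E F+r)\le e^{-r^2/(2L^2)}$ for $r>0$. It implies that $\E\exp(2\beta(F-\E F)_+^2)\le2$ for $\beta\le(8L^2)^{-1}$. Since $F^2\le2(\E F)^2+2(F-\E F)_+^2$, we obtain \eqref{eq:gauss}.
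\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Fix $\eps$, and write $\cC=\cC_{\z_\eps}$ and $M_j=M_j[\z_\eps]$. We work on $[0,T]$. The same argument, with the same $K_\eps$, applies on every $[0,t]$.

\textit{Step 1: a system of differential inequalities.} Let $\Pi_N=\sum_{j\le N}P_j$, $r\in[\frac{31}{40},\frac{39}{40}]$ and $\|f\|_{C_T\HH^{r-2}}\le1$. Let $v=\Pi_Nv$ solve the finite-dimensional system
\begin{equation}\label{eq:galerkin}
\dot v+Av+\Pi_N\cC v=\Pi_Nf,\qquad v(0)=0 .
\end{equation}
Set $x_j=2^{rj}\|P_jv\|$. Testing with $P_jv$ and using \eqref{eq:shell} gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}x_j^2\le-\lambda_14^jx_j^2+CM_jx_j\,2^j\sum_la_{j-l}x_l+C4^jx_j .
\]
By Young's and Jensen's inequalities, with $C_1$ depending only on $\OO$,
\begin{equation}\label{eq:system}
\frac{\mathrm d}{\mathrm dt}x_j^2\le\big(C_1M_j^2-\lambda_14^j\big)x_j^2+4^j\Big(C_1+\frac{\lambda_1}4\sum_la_{j-l}x_l^2\Big).
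\end{equation}
The random coefficient now appears only on the diagonal.

\textit{Step 2: summation over paths.} For a step function $m\colon I\to\N_0$, let
\[
\mathcal E[m]=\exp\int_I\big(C_1M_{m(t)}(t)^2-\lambda_14^{m(t)}\big)\dd t .
\]
With $j_0=j$ and $t_0=t$, define
\[
G_j(t)=C_1\sum_{n=0}^\infty\Big(\frac{\lambda_1}4\Big)^n\sum_{j_1,\dots,j_n\ge0}\ \prod_{k=1}^na_{j_{k-1}-j_k}\prod_{k=0}^n4^{j_k}\int_{t>t_1>\dots>t_{n+1}>0}\mathcal E[m]\dd t_1\cdots\dd t_{n+1},
\]
where $m=j_k$ on $(t_{k+1},t_k]$. This series arises by iterating Duhamel's formula for \eqref{eq:system}. For fixed $N$ the remainder of the iteration tends to zero, because the system is finite and has bounded coefficients. Therefore $x_j^2\le G_j$. Note that $G_j$ does not depend on $N$, $r$ or $f$.

Choose $\sigma(q)$ such that $C_0C_1\sigma(q)^2\le\min\{\frac1{2q},\frac{\lambda_1}2\}$. Lemma \ref{lem:gauss} with $\beta=2qC_1$ yields
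\[
\|\mathcal E[m]\|_{L^{2q}(\Omega)}\le2\exp\Big(-\frac{\lambda_1}2\sum_{k=0}^n4^{j_k}(t_k-t_{k+1})\Big).
\]
The factor $2$ occurs once for each path, whatever its number of jumps. We apply Minkowski's inequality. Each time integral, together with its factor $4^{j_k}$, contributes at most $2/\lambda_1$. Thus
\begin{equation}\label{eq:Gbound}
\|G_j(t)\|_{L^{2q}(\Omega)}\le2C_1\sum_{n=0}^\infty\Big(\frac{\lambda_1}4\Big)^n\Big(\frac2{\lambda_1}\Big)^{n+1}=\frac{8C_1}{\lambda_1}.
\end{equation}

\textit{Step 3: a pathwise estimate.} By monotone convergence, $(G_j)$ satisfies the Duhamel form of \eqref{eq:system} with equality. By \eqref{eq:Gbound}, $\sum_la_{j-l}G_l$ is almost surely integrable in time. So $G_j$ is absolutely continuous, $G_j(0)=0$, and \eqref{eq:system} holds with equality for $G_j$ in place of $x_j^2$. H\"older's inequality and Lemma \ref{lem:gauss} give $\|\dot G_j(t)\|_{L^q(\Omega)}\lesssim4^j$. Hence
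\[
\E\sup_{t\le T}G_j(t)^q\le q\int_0^T\E\big[G_j^{q-1}|\dot G_j|\big]\dd t\lesssim4^j .
\]
Let $G^*=\sup_{j,t}4^{-\kappa j}G_j(t)$. Since $\kappa q>1$, we find $\E(G^*)^q\lesssim\sum_j4^{(1-\kappa q)j}<\infty$, uniformly in $\eps$ and $\sigma\le\sigma(q)$. From $x_j^2\le4^{\kappa j}G^*$ we conclude that all solutions of \eqref{eq:galerkin} satisfy
\begin{equation}\label{eq:apriori}
\|v\|_{C_T\HH^{r-2\kappa}}\lesssim\sqrt{G^*}\,\|f\|_{C_T\HH^{r-2}},
\end{equation}
uniformly in $N$.

\textit{Step 4: existence and uniqueness.} Let $h\in\XX_T^s$, and let $v_N$ solve \eqref{eq:galerkin} with $f=-\cC h$. By \eqref{eq:Cmap} and \eqref{eq:apriori} with $r=s-\kappa$, the $v_N$ are bounded in $C_T\HH^{s-3\kappa}$. Since $v_N=-\Pi_N\cI\cC(v_N+h)$, a second application of \eqref{eq:Cmap} gives
\[
\|v_N+h\|_{\XX_T^{s-7\kappa}}\le K_\eps\|h\|_{\XX_T^s},\qquad K_\eps:=C\big(1+\sqrt{G^*}\big)\big(1+\|\z_\eps\|_{\DD_T}\big)^2 .
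\]
By Step 3 and Proposition \ref{prop:extension}, $K_\eps$ is bounded in $L^q(\Omega)$. As $s-7\kappa>\frac45$, the Arzel\`a--Ascoli theorem provides a subsequence of $v_N+h$ that converges in $C_T\HH^{4/5}$. Its limit solves \eqref{eq:lin} and, since $7\kappa<\frac1{20}$, obeys the stated bound.

If $w\in C_T\HH^{4/5}$ solves \eqref{eq:lin} with $h=0$, then $\Pi_Nw$ solves \eqref{eq:galerkin} with $f=-\cC(w-\Pi_Nw)$. By \eqref{eq:Cmap}, this $f$ tends to zero in $C_T\HH^{r-2}$ for $r=\frac45-\kappa$. So $w=0$ by \eqref{eq:apriori}.

Finally, uniqueness gives
\[
\cR_\eps-\cR_0=\cR_\eps\cI\cC_{\z_0-\z_\eps}\cR_0,\qquad\cR_0-\id=-\cR_0\cI\cC_{\z_0}.
\]
The three factors in the first identity map $\XX_T^{19/20}\to\XX_T^{9/10}\to\XX_T^{17/20}\to\XX_T^{4/5}$, and the second identity is estimated in the same way. This proves \eqref{eq:Rdiff}.
\end{proof}

\section{The Navier--Stokes equations with white-noise boundary data}\label{sec:NS}
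It remains to subtract the extension and solve a problem with zero boundary values. For $\eps\in[0,1]$ let $h_\eps=e^{-\cdot A}u_0-\cI f_\eps$ and
\[
\cN_\eps(w)=-\cI\PP\dv\big(w\otimes w+(z_\eps^\flat-p_\eps)\otimes w+w\otimes(z_\eps^\flat-p_\eps)\big).
\]
For $\eps>0$, the mild form of the equation for $w=u_\eps-z_\eps$ is
\begin{equation}\label{eq:w}
w+\cI\cC_{\z_\eps}w=h_\eps+\cN_\eps(w).
\end{equation}
This equation also makes sense for $\eps=0$. Indeed, let $w\in\XX_T^{4/5}$. Since $d\le3$, we have $\HH^{4/5}\hookrightarrow L^4$, and so $w\otimes w\in C_T^\kappa L^2$. Lemma \ref{lem:hardy} gives $z_\eps^\flat\otimes w\in C_T^\kappa L^2$, and \eqref{eq:young} gives $p_\eps\otimes w\in C_T^{-\kappa/2}L^2$. By \eqref{eq:IF},
\begin{equation}\label{eq:Nmap}
h_\eps\in\XX_T^{19/20},\qquad\cN_\eps\colon\XX_T^{4/5}\to C_T^{2\kappa}\HH^{19/20},
\end{equation}
and $\cN_\eps$ is the sum of a bounded linear and a bounded quadratic map. The gain of regularity in \eqref{eq:Nmap} makes up for the loss in Theorem \ref{thm:linear}.

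\begin{theorem}\label{thm:remainder}
Let $\sigma\le\sigma_0$ and $u_0\in\HH^1$. Almost surely, \eqref{eq:w} with $\eps=0$ has a unique maximal solution $w^0$ on an interval $[0,T_*)$, in the class of functions that belong to $\XX_t^{4/5}$ for all $t<T_*$. The time $T_*$ is a positive stopping time, and $\|w^0\|_{\XX_t^{4/5}}\to\infty$ as $t\uparrow T_*$ if $T_*<\infty$.

Moreover, for every $T>0$ we have $\Prob(T_\eps\le T<T_*)\to0$ as $\eps\to0$, and $u_\eps-z_\eps\to w^0$ in probability in $\XX_T^{4/5}$ on $\{T<T_*\}$.
\end{theorem}

\begin{proof}
\textit{Step 1: existence and uniqueness.} In this proof, $|\cdot|_t$ denotes the norm of $\XX_t^{4/5}$. By Theorem \ref{thm:linear}, \eqref{eq:w} is equivalent to
\[
w=\Phi(w):=\cR(h+\cN(w)),
\]
where we omit $\eps$. The map $\Phi$ is causal and $\Phi(w)(0)=u_0$. For $\delta\le1$ we have $\|D\|_{C^\kappa_{t+\delta}}\le\|D\|_{C^\kappa_t}+2\delta^\kappa\|D\|_{C^{2\kappa}_{t+\delta}}$. Applying this to $D=\cN(v)-\cN(v')$ gives
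\begin{equation}\label{eq:volterra}
|\Phi(v)-\Phi(v')|_{t+\delta}\le L_R\big(|v-v'|_t+\delta^\kappa|v-v'|_{t+\delta}\big)\quad\text{if }|v|_{t+\delta},|v'|_{t+\delta}\le R,
\end{equation}
for $t+\delta\le T$. The constant $L_R$ depends only on $R$, $T$ and bounds for the norms of $\cR$ and $\cN$. Uniqueness follows from \eqref{eq:volterra}.

Suppose that $w$ is a solution on $[0,t]$ with $|w|_t\le R$. For $t=0$ this just means that $w(0)=u_0$. Choose
\[
R'\ge R+1+\sup_{|v|_T\le R}|\Phi(v)|_T\qquad\text{and}\qquad\delta>0\ \text{ with }\ 2R'L_{R'}\delta^\kappa\le1 .
\]
Consider the set of all $v$ with $v=w$ on $[0,t]$ and $|v|_{t+\delta}\le R'$. It contains the constant continuation of $w$. Comparing with this continuation in \eqref{eq:volterra}, we see that $\Phi$ maps the set into itself, and it is a contraction there. Hence $w$ extends to $[0,t+\delta]$ with norm at most $R'$, where $\delta$ does not depend on $t$.

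The constructions for different $T$ agree by causality. We obtain a maximal solution, $T_*>0$, and the blow-up criterion.

\textit{Step 2: stability.} Suppose that $w=\Phi(w)$ on $[0,T]$, and let $R=|w|_T+1$. Let $\Phi'$ be formed from a second triple $(\cR',h',\cN')$ of the same kind, at distance $\epsilon_0\le1$ from $(\cR,h,\cN)$ in the norms of \eqref{eq:Rdiff} and \eqref{eq:Nmap}. Choose $R'$ and $\delta$ that work for all such triples. As long as the solution $w'$ of $w'=\Phi'(w')$ satisfies $|w'|_t\le R$, it extends to $[0,t+\delta]$, and \eqref{eq:volterra} gives
\[
|w-w'|_{t+\delta}\le C\epsilon_0+2L_{R'}|w-w'|_t .
\]
The number of steps needed to reach $T$ is fixed. So for small $\epsilon_0$, the solution $w'$ exists on $[0,T]$ and $|w-w'|_T\lesssim\epsilon_0$.

In particular, solvability on $[0,t]$ is an open condition on the triple restricted to $[0,t]$. This triple is adapted, and solvability on $[0,t]$ is equivalent to $T_*>t$. Thus $T_*$ is a stopping time.

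\textit{Step 3: convergence.} By Proposition \ref{prop:extension} and \eqref{eq:Rdiff}, $(\cR_\eps,h_\eps,\cN_\eps)\to(\cR_0,h_0,\cN_0)$ in probability. By Step 2, on $\{T<T_*\}$ and outside an event whose probability tends to zero, \eqref{eq:w} has a solution $w^\eps$ on $[0,T]$, and $w^\eps\to w^0$ in probability in $\XX_T^{4/5}$.

For $t<T_\eps$, the field $u_\eps-z_\eps$ belongs to $C_t\HH^1\cap H^1(0,t;\HH^0)\subseteq\XX_t^{4/5}$ and solves \eqref{eq:w}. By uniqueness it equals $w^\eps$, so it is bounded in $L^4$ on $[0,T]\cap[0,T_\eps)$. Test its equation with $Aw^\eps$, recall that $z_\eps$ is smooth, and use
\[
|\langle(w\cdot\nabla)w,Aw\rangle|\lesssim\|w\|_{L^4}\|w\|_1^{1/4}\|w\|_2^{7/4}.
\]
Young's and Gronwall's inequalities bound $\|w^\eps\|_1$ on this interval. Hence $T_\eps>T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $u:=z_0+w^0$. Neither $u$ nor $T_*$ depends on $\eta$, by Proposition \ref{prop:extension} and uniqueness. Assertion (i) follows from Proposition \ref{prop:extension} and Theorem \ref{thm:remainder}.

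For (ii), note that $w^0\in C_T\HH^{4/5}$ has zero trace. Its restriction to $\{\varrho=y\}$ therefore tends to zero in $C_TL^2(\Gamma)$. In \eqref{eq:zdef}, the terms containing $JV$ tend to zero, and each smooth coefficient differs by $O(y)$ from its value on $\Gamma$. By Proposition \ref{prop:profiles}(ii), $\theta_i^0(g_i^\sharp-\tilde k_i)-\zeta_i^0\nabla\phi_i$ tends to zero, and the remaining terms give the stated limit with
\[
S_0=\sum_i\big(b_2\,g_i\dv_\Gamma g_i-b_1\nabla_{g_i}g_i\big).
\]

For (iii), we may assume that $q>1/\kappa$, and we can use the same $r_0$ for all $\varsigma\in(0,1]$. At $\varsigma=0$ we have $\cR_0=\id$, and \eqref{eq:w} is the Navier--Stokes problem with zero boundary value. By assumption it is solvable on $[0,T]$. By Step 2 of the previous proof, there is a deterministic $\epsilon_0>0$ such that $T_*>T$ whenever $(\cR_0,h_0,\cN_0)$ is within distance $\epsilon_0$ of its value at $\varsigma=0$.

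The fields $\z_0$, $z_0^\flat$, $p_0$ and $f_0$ are polynomials in $\varsigma$ without constant term. If $\varsigma\sigma\le\sigma(2q)$, then $K_0$ is bounded in $L^{2q}(\Omega)$, uniformly in $\varsigma$. By \eqref{eq:Rdiff}, the distance in question is $O(\varsigma)$ in $L^q(\Omega)$. Markov's inequality completes the proof.
\end{proof}

\begin{remark}
The only part of $u$ that need not be a function of time is the potential flow $p_0$. The proof shows that $u_\eps+p_\eps$ converges to $v:=u+p_0$ in $C_TL^2(\OO,\varrho^\gamma)$ for every $\gamma>1$. Since $\dv(p_\eps\otimes p_\eps)$ is a gradient, we can pass to the limit in the weak formulation. For every divergence-free $\phi\in C_{\rm c}^\infty((0,T_*)\times\OO;\R^d)$ we obtain
\[
\langle u,\partial_t\phi+\Delta\phi\rangle+\langle v\otimes v-v\otimes p_0-p_0\otimes v,\nabla\phi\rangle=0,
\]
where the products with $p_0$ are defined by \eqref{eq:young}. Thus $u$ solves the Navier--Stokes equations in the interior, with the square of the potential flow absorbed into the pressure.
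\end{remark}

\end{document}
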